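\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\cI{\mathcal I}\def\cH{\mathcal H}\def\cQ{\mathcal Q}
\def\km{\mathfrak m}\def\kp{\mathfrak p}\def\by{\mathbf y}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title{Quadratic equations over Stein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $r$ quadratic forms in more than $2^{n+8}r$ variables over the field of meromorphic functions on an irreducible Stein space of dimension~$n$ have a nontrivial common zero. This is the Tsen--Lang bound up to an absolute constant, and it determines the order of magnitude of the $u$-invariant of these fields. We also answer negatively a question of Benoist on the torsion of Bloch--Ogus sheaves in Stein geometry.
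\end{abstract}

\maketitle

\section{Introduction}

\subsection{A Tsen--Lang theorem for quadrics in Stein geometry}

By the theorem of Tsen and Lang \cite{Lang}, any $r$ quadratic forms in more than $2^nr$ variables over the function field of a complex algebraic variety of dimension $n$ have a nontrivial common zero. The proof counts the coefficients of polynomials of bounded degree.

Let $S$ be a reduced and irreducible Stein space of dimension $n$, for instance $S=\C^n$. No such count is available over the field $\cM(S)$ of meromorphic functions on $S$. In addition, a single quadratic form over $\cM(S)$ may have singularities of unbounded complexity at infinity. Our main result is that the Tsen--Lang bound nevertheless holds, up to a factor depending on none of $S$, $n$ and $r$.

\begin{thm}[see \S\ref{parproof}]\label{thmain}
Let $S$ be a reduced and irreducible Stein space of dimension $n$. Any $r$ quadratic forms in $N>2^{n+8}r$ variables over $\cM(S)$ have a nontrivial common zero.
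\end{thm}

Recall that the $u$-invariant $u(F)$ of a field $F$ containing $\C$ is the supremum of the ranks of the anisotropic quadratic forms over $F$.

\begin{cor}\label{coru}
Let $S$ be as in Theorem \ref{thmain}. Then
$$2^n\leq u(\cM(S))\leq 2^{n+8}.$$
If $F/\cM(S)$ has transcendence degree $t$, then $u(F)\leq 2^{n+t+8}$.
\end{cor}

Theorem \ref{thmain} falls short of a full Tsen--Lang theorem in two ways. We could not remove the factor $2^8$ (which we did not try to optimize), and we do not treat forms of degree $\geq 3$.

\subsection{Galois cohomology and comparison theorems}

Combined with the Milnor conjectures, Corollary \ref{coru} bounds Galois cohomology modulo $2$.

\begin{cor}\label{corcd}
Let $S$ be as in Theorem \ref{thmain}. The field $\cM(S)$ has cohomological $2$-dimension $\leq n+8$. For $k\geq 1$, any class in $H^k(\cM(S),\Z/2)$ is killed by adjoining $2^{n+7}$ square roots.
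\end{cor}

Benoist \cite{Benoist} proved that the \'etale cohomology of a finite-dimensional Stein algebra $\cO(S)$ with finite coefficients is the singular cohomology of $S$. He left open whether the \textit{generic comparison morphisms}
\begin{equation}\label{compagen}
\underset{a}{\mathrm{colim}}\,H^k_{\et}(\Spec(\cO(S)[\tfrac1a]),\Z/m)\to\underset{a}{\mathrm{colim}}\,H^k(S\setminus\{a=0\},\Z/m),
\end{equation}
where $S$ is reduced and $a$ runs over all nonzerodivisors, are bijective in dimension $\geq3$ (see \cite[\S1.3]{Benoist}). We do not settle this question. We show in Proposition \ref{propindex} that a positive answer would give uniform bounds on the splitting degrees of Galois cohomology classes of complex function fields, which, as far as we know, are not available for odd $m$ and $k\geq3$. We also answer a question of \cite[\S5.5]{Benoist} about the Zariski sheaf $\cH^k_S(\Z)$ on $\Spec(\cO(S))$ associated with $U\mapsto H^k(U^{\an},\Z)$.

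\begin{thm}[see \S\ref{partorsion}]\label{thtorsion}
There is a normal Stein space $S$ of dimension $2$ (with infinitely many connected components) such that $\cH^2_S(\Z)$ is not torsion-free.
\end{thm}

\subsection{Previous works}

For Stein surfaces, Benoist \cite{Surface} computed the cohomological dimension of $\cM(S)$ and solved its period-index problem, with an application to the $u$-invariant. In any dimension, he computed the cohomological dimension of fields of meromorphic germs along Stein compacta \cite{Compacta}. The $u$-invariant of fields of power series in three variables was studied by Hu \cite{Hu}. We are not aware of a published bound on $u(\cM(S))$ for $n\geq3$. In another direction, Beraldo \cite{Beraldo} extended the Tsen--Lang theorem to nonreal function fields over $\R$.

Du, Guo and Xie \cite{DGX} proved that proper holomorphic submersions with projective rationally connected fibers are Oka maps. This applies to smooth Fano intersections of quadrics with good reduction everywhere. The difficulty in Theorem \ref{thmain} is the locus of bad reduction, and we do not use their theorem.

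\subsection{Semistable models}

Say that a symmetric bilinear map $b:V\times V\to W$ of finite-dimensional $\C$-vector spaces has \textit{slope} $\geq\tau$ if
$$\dim(V/V')\geq\tau\dim(W/b(V',V'))\textrm{ for all subspaces }V'\subset V,$$
where $b(V',V')$ denotes a linear span. A \textit{stratification} of an $n$-dimensional complex space $S$ is a chain $S=Z_n\supset\dots\supset Z_{-1}=\varnothing$ of closed analytic subsets with $\dim Z_m\leq m$.

After clearing denominators, our equations define a symmetric bilinear map $b:\cO_S^N\times\cO_S^N\to\cO_S^r$. A \textit{model} of $b$ is a pair of coherent subsheaves $0\neq\cV\subset\cO_S^N$ and $\cW\subset\cO_S^r$ with $b(\cV,\cV)\subset\cW$. Its \textit{fiber} at $x\in S$ is the induced bilinear map on $\cV_x/\km_x\cV_x$ with values in $\cW_x/\km_x\cW_x$. Models need not be locally free, and the dimensions of their fibers may be unbounded.

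\begin{thm}[see \S\ref{parmodel}]\label{thmodel}
Let $S$ be a reduced and irreducible Stein space of dimension $n$. If $\sigma>0$ and $N>2^n\sigma r$, there are a model of $b$ and a stratification of $S$ such that the fiber at any $x\in Z_m\setminus Z_{m-1}$ has slope $\geq 2^{m-1}\sigma$.
\end{thm}

This is a higher-dimensional counterpart of the minimization of systems of $p$-adic quadratic forms used by Heath-Brown \cite{HB}, on which Leep's computation of the $u$-invariant of $p$-adic function fields rests \cite{Leep}. We minimize at the generic points of the strata, from the largest to the smallest. The main point is that a minimum exists (Proposition \ref{propbounded}). To lose no more than a factor $2$ per dimension, we use a notion of semistability defined by filtrations, which survives field extensions by an argument of Kempf \cite{Kempf}.

\subsection{An Oka principle}

Let $q(y):=b(y,y)$. The second half of the proof of Theorem \ref{thmain} is the following statement.

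\begin{thm}[see \S\ref{parboxes}]\label{thOka}
Let $(\cV,\cW)$ be a model over a stratified, reduced and irreducible Stein space $S$. If its fiber at any $x\in Z_m\setminus Z_{m-1}$ has slope $\geq2^{m+7}$, there is a nonzero $y\in\cO(S)^N$ with $q(y)=0$.
\end{thm}

We follow Cartan's induction on the dimension of boxes, as in the proof of Theorems A and B (see \cite{GR}). To glue two solutions $y^-$ and $y^+$ across a wall $\{\mathrm{Re}\,z=0\}$, we join them along the wall by a conic $\zeta^{-1}y^-+v+\zeta y^+$ of solutions, and substitute $\zeta=e^{Tz}$ for large $T$. The conic is a smoothing of a chain of two free lines, as in the theory of rationally connected varieties. Finding $v$ is a problem of the same type on a box of smaller dimension. A stratum of dimension $m$ meets no intersection of more than $2m$ general walls, so the slope required along it is polynomial in $m$, whereas Theorem \ref{thmodel} provides an exponential slope. This is why the constant in Theorem \ref{thmain} is absolute.

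\subsection{Structure of the article}

Section \ref{secalg} contains the algebra of semistability, which we use in Section \ref{secmodel} to prove Theorem \ref{thmodel}. The dimension estimates of Section \ref{secconf} are applied in Section \ref{secOka} to prove Theorem \ref{thOka}, and then Theorem \ref{thmain} and its corollaries. Section \ref{seccompa} concerns comparison theorems and is independent of the others.

\subsection{Conventions}

Complex spaces are Hausdorff and second-countable. A property holds at a \textit{general} point of an irreducible complex space if it holds outside of a nowhere dense closed analytic subset. We let $\ell(-)$ denote the length of a module. We use Narasimhan's theorem \cite{Nar} that a reduced Stein space of dimension $n$ admits a proper injective holomorphic map to $\C^{2n+1}$.

\section{Semistable quadratic modules}\label{secalg}

In this section, $A$ is a noetherian local $\C$-algebra.

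\subsection{Pairs and filtrations}

A \textit{quadratic module} $E=(V,W,b)$ consists of finitely generated $A$-modules $V$ and $W$ and of a symmetric bilinear map $b:V\times V\to W$. A \textit{pair} in $E$ consists of submodules $V'\subset V$ and $W'\subset W$ of finite colength with $b(V',V')\subset W'$. For $\sigma>0$, set
$$\delta_\sigma(V',W'):=\sigma\,\ell(W/W')-\ell(V/V').$$

A \textit{filtration} $F$ of $E$ consists of increasing right-continuous families $(V_s)_{s\geq0}$ and $(W_s)_{s\geq0}$ of submodules of finite colength, equal to $V$ and $W$ for large $s$, such that $b(V_s,V_t)\subset W_{s+t}$ for all real numbers $s,t\geq0$. Set
\begin{equation}\label{deltaF}
\delta_\sigma(F):=\frac\sigma2\int_0^\infty\ell(W/W_s)\,ds-\int_0^\infty\ell(V/V_s)\,ds=\int_0^\infty\delta_\sigma(V_s,W_{2s})\,ds.
\end{equation}
We say that $E$ is $\sigma$-\textit{semistable} if $\delta_\sigma(F)\leq0$ for all filtrations $F$. It is then $\sigma'$-semistable for all $\sigma'\leq\sigma$.

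\begin{lem}\label{lembasic}
Let $E$ be a quadratic module.
\begin{enumerate}
\item[(i)] If $\delta_\sigma\leq0$ on all pairs, then $E$ is $\sigma$-semistable.
\item[(ii)] If $E$ is $\sigma$-semistable, then $\delta_{\sigma/2}\leq0$ on all pairs.
\item[(iii)] Assume that $\delta_\beta\leq C$ on all pairs, for some $\beta>\sigma$. There is an integer $k$ depending only on $(C,\beta,\sigma)$ such that $E$ is $\sigma$-semistable if $E/\km^kE$ is.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from \eqref{deltaF}. For (ii), use the filtration equal to $(V',W')$ for $s<1$ and to $(V,W)$ for $s\geq1$.

To prove (iii), assume that $\delta_\sigma(F)>0$. Let $s_0$ be minimal with $\delta_\sigma(V_{s_0},W_{2s_0})>0$. The filtration $F':=(V_{s_0+s},W_{2s_0+s})_{s\geq0}$ satisfies $\delta_\sigma(F')\geq\delta_\sigma(F)>0$. One has $(\beta-\sigma)\ell(W/W_{2s_0})<C$ and $\ell(V/V_{s_0})<\sigma\ell(W/W_{2s_0})$. So $F'$ comes from $E/\km^kE$ as soon as $k$ exceeds the resulting bounds on these two lengths.
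\end{proof}

\subsection{Extension of scalars}

The next lemma adapts Kempf's argument for the rationality of optimal destabilizing flags \cite{Kempf}.

\begin{lem}\label{lemKempf}
Let $\kappa\supset\C$ be a field and let $A$ be a finite local $\kappa$-algebra with residue field $\kappa$. If $E$ is $\sigma$-semistable, then so is $E\otimes_\kappa\bar\kappa$.
\end{lem}

\begin{proof}
Let $F$ be a filtration of $E\otimes_\kappa\bar\kappa$. Choose adapted $\bar\kappa$-bases of $V\otimes\bar\kappa$ and $W\otimes\bar\kappa$, with weights $a_i\geq0$ and $c_j\geq0$. Then $\delta_\sigma(F)=\frac\sigma2\sum c_j-\sum a_i$. Set
$$\phi(F):=\delta_\sigma(F)-\sum a_i^2-\sum c_j^2.$$
Given flags of submodules, the weights that turn them into a filtration form a closed cone. This cone depends only on the dimensions of the terms of the flags and on the inclusions $b(V^i,V^{i'})\subset W^j$ that they satisfy. As there are finitely many such cones, $\phi$ attains its maximum.

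Let $F=(V_s,W_s)$ and $F'=(V'_s,W'_s)$ be two maximizers. Define $V''_s$ to be the sum of the $V_t\cap V'_{t'}$ with $t+t'=2s$, and define $W''_s$ similarly. This is a filtration $F''$, because
$$b(V_t\cap V'_{t'},V_u\cap V'_{u'})\subset W_{t+u}\cap W'_{t'+u'}.$$
In bases adapted to both $F$ and $F'$, the weights of $F''$ are the averages of those of $F$ and $F'$. Strict concavity forces $F=F'$. The maximizer is therefore Galois-invariant, hence defined over $\kappa$. As $E$ is $\sigma$-semistable, one has $\phi\leq0$. Multiplying the weights of an arbitrary filtration by a small positive number shows that $\delta_\sigma\leq0$.
\end{proof}

\subsection{Hyperplane sections}\label{parcut}

Fix $h\in\km$ and a pair $(V',W')$ in $E$. For integers $i\geq0$, define
$$V_i:=\{v\in V\mid h^iv\in V'\}\textrm{\quad and\quad}W_i:=\{w\in W\mid h^iw\in W'\},$$
so $b(V_i,V_{i'})\subset W_{i+i'}$. Set $\mu_i:=\ell(V/(V_i+hV))$ and $\nu_i:=\ell(W/(W_i+hW))$. These sequences are nonincreasing. Writing $Q:=V/V'$, one has $V/V_i\simeq h^iQ$, hence $\mu_i=\ell(h^iQ/h^{i+1}Q)$. The same holds for $W$, so
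\begin{equation}\label{layers}
\ell(V/V')=\sum_{i\geq0}\mu_i\textrm{\quad and\quad}\ell(W/W')=\sum_{i\geq0}\nu_i.
\end{equation}

\begin{lem}\label{lemcut}
If $E/hE$ is $2\sigma$-semistable, then $E$ is $\sigma$-semistable.
\end{lem}

\begin{proof}
The images of the $V_{\lfloor s\rfloor}$ and the $W_{\lfloor s\rfloor}$ form a filtration $F$ of $E/hE$. By \eqref{layers}, one has $\delta_\sigma(V',W')=\delta_{2\sigma}(F)\leq0$. Apply Lemma \ref{lembasic} (i).
\end{proof}

\section{Semistable models over Stein spaces}\label{secmodel}

The goal of this section is to prove Theorem \ref{thmodel}, whose notation we keep. Choose real numbers $\sigma=\sigma_0,\dots,\sigma_{n+1}$ with $\sigma_{j+1}>2\sigma_j$ and $\sigma_nr<N$. Set $\beta_j:=\sigma_{j+1}/2$, so $\beta_j>\sigma_j$ and $\beta_{j+1}>2\beta_j$.

\subsection{Slices}\label{parslices}

The following lemma is classical.

\begin{lem}\label{lemproj}
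Let $z:Z\to\C^{j+1}$ be a holomorphic map with discrete fibers, where $\dim Z\leq j$. Its composition with some linear projection $\C^{j+1}\to\C^j$ has discrete fibers.
\end{lem}

\begin{proof}
One can cover $Z$ by countably many open sets, each of which is mapped finitely into a hypersurface $H$ of an open subset of $\C^{j+1}$. It suffices to see that the directions of the germs of lines contained in such an $H$ form a set of measure zero. The pairs (point, direction) defining such germs form an analytic set. If the claim failed, Sard's theorem would give a local holomorphic map $v\mapsto p(v)$ on an affine chart of the space of directions, with $p(v)+tv\in H$ for small $t$. This is absurd, as the Jacobian of $(v,t)\mapsto p(v)+tv$ is, up to sign, a monic polynomial in $t$.
\end{proof}

For $-1\leq m\leq n$, we say that a model $(\cV,\cW)$ is \textit{prepared above dimension} $m$ if we are given closed analytic subsets $S=Z_n\supset\dots\supset Z_m$ with $\dim Z_j\leq j$ (so $Z_{-1}=\varnothing$), and holomorphic maps $z_j:S\to\C^j$ for $\max(m,0)\leq j\leq n$, such that:
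\begin{enumerate}
\item[(a)] $z_j|_{Z_j}$ has discrete fibers, and $z_j$ is a linear projection of $z_{j+1}$ if $j<n$;
\item[(b)] for $j>m$ and $x\notin Z_{j-1}$, the quadratic module
$$E_{j,x}:=(\cV_x,\cW_x,b)\otimes\cO_{S,x}/(z_j-z_j(x))$$
is $\sigma_j$-semistable.
\end{enumerate}
By Narasimhan's theorem and Lemma \ref{lemproj}, the model $(\cO_S^N,\cO_S^r)$ is prepared above dimension $n$. Until the end of \S\ref{parbounded}, we fix a model prepared above dimension $m\geq0$, and an irreducible component $\Sigma$ of $Z_m$ of dimension $m$. Let $\cI$ be its ideal sheaf and set $\kp:=\cI(S)$ and $\kappa:=\cM(\Sigma)$.

Fix $j\geq m$ and $k\geq1$. Pull back $\cO_S$, $\cV$ and $\cW$ to $\Sigma\times_{\C^j}S$, reduce modulo the $k$-th power of the ideal of the diagonal, and push forward to $\Sigma$. This yields coherent sheaves on $\Sigma$ whose fibers form the algebra $\cO_{S,x}/(z_j-z_j(x),\km_x^k)$ and the quadratic module $E_{j,x}/\km_x^k$. Off the zero locus of some nonzero $a\in\cO(\Sigma)$, these sheaves have bases of global sections, in which all structure constants lie in $\cO(\Sigma)[\frac1a]$. They define a quadratic module $E_{j,k}$ over a finite local $\kappa$-algebra. We deduce:
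\begin{equation}\label{generic}
\parbox{.85\textwidth}{\textit{a constructible condition on the structure constants has the same truth value for $E_{j,x}/\km_x^k$, with $x\in\Sigma$ general, as for $E_{j,k}\otimes_\kappa\bar\kappa$.}}
\end{equation}
Such a condition may also involve the class of a fixed function $h-h(x)$ with $h\in\cO(S)$.

As $z_m|_\Sigma$ is generically a local biholomorphism, so is $\Sigma\times_{\C^m}S\to S$ at a general point of the diagonal. Pulling back by this map therefore induces an isomorphism
\begin{equation}\label{genericpoint}
\big((\cV/\cI^k\cV)(S)_\kp,(\cW/\cI^k\cW)(S)_\kp\big)\xrightarrow{\ \sim\ }E_{m,k},
\end{equation}
and similarly for the rings of scalars. Indeed, it does so on the graded pieces of the $\cI$-adic filtrations, which are generic fibers of coherent sheaves on $\Sigma$.

\subsection{Boundedness}\label{parbounded}

\begin{prop}\label{propbounded}
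For $m\leq j\leq n$, there is a constant $C_j$ such that, for $x\in\Sigma$ general, one has $\delta_{\beta_j}\leq C_j$ on all pairs in $E_{j,x}$.
\end{prop}

\begin{proof}
Only countably many conditions as in \eqref{generic} occur in this proof. Fix $x_0\in\Sigma$ at which all of them take their general truth value. We argue by descending induction on $j$.

Let $j=n$. As $z_n$ has discrete fibers, there is $k$ with $\km_{x_0}^kE_{n,x_0}=\km_{x_0}^{k+1}E_{n,x_0}$. The same equality holds for $x$ general. By Nakayama's lemma, the length of $E_{n,x}$ is then bounded, which suffices.

Let $j<n$. After a linear change of coordinates, write $z_{j+1}=(z_j,h)$. When working in $E_{j,x}$, we subtract a constant from $h$ so that $h(x)=0$.

\textit{Step 1: reduction to pairs with $\mu_0$ and $\nu_0$ bounded.} Let $(V',W')$ be a pair in $E_{j,x}=(V,W,b)$, and use the notation of \S\ref{parcut}. By \eqref{layers},
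$$\delta_{\beta_j}(V',W')=\sum_{i\geq0}\big(\beta_j(\nu_{2i}+\nu_{2i+1})-\mu_i\big).$$
We may assume that some term is positive. Replacing $(V',W')$ with $(V_i,W_{2i})$ deletes the first $i$ terms, so we may assume that the initial term is positive. Then $\mu_0<2\beta_j\nu_0$. The induction hypothesis, applied in $E_{j+1,x}=E_{j,x}/h$, gives $\beta_{j+1}\nu_0-\mu_0\leq C_{j+1}$. As $\beta_{j+1}>2\beta_j$, we get $\mu_0,\nu_0\leq D$ for an integer $D$ independent of the pair and of the general point $x$.

\textit{Step 2: deforming flags.} A \textit{type} consists of two strictly decreasing sequences $(\mu^i)$ and $(\nu^k)$ in $\{0,\dots,D\}$, and of a set of triples of indices $(i,i',k)$. There are finitely many types. A flag of this type consists of increasing chains of submodules $V^i$ and $W^k$ of colengths $\mu^i$ and $\nu^k$, with $b(V^i,V^{i'})\subset W^k$ for all the given triples. An $L$-\textit{jet} of this type at $x$ consists of chains in $E_{j,x}/h^L$ satisfying the same inclusions, whose quotients are free of ranks $\mu^i$ and $\nu^k$ over $\C[h]/(h^L)$. These quotients are killed by $\km_x^{DL}$, so the existence of an $L$-jet is a condition as in \eqref{generic}.

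Let $X$ be an open neighborhood of $x_0$ in the possibly nonreduced fiber of $z_j$, with $X\cap Z_j=\{x_0\}$. Say that a type is \textit{realized} if the restriction of $(\cV,\cW)$ to some fiber $X_a$ of $h:X\to\C$ with $a\neq0$ has a flag of subsheaves of this type. We claim that there is $L\geq1$ such that, for $x$ general, the type of any $L$-jet at $x$ is realized.

Fix a type that is not realized. Flags of this type on the fibers of $h$ are represented by a complex space $\cQ\to\C$, which is a closed subspace of a fiber product of relative Douady spaces \cite{Pourcin}. All its points lie over $0$, so $h$ is locally nilpotent on $\cQ$. The flags whose quotients are supported at $x_0$ form a compact subset of $\cQ$, as they are parametrized by a closed subset of a product of Grassmannians. For large $L$, one thus has $h^{L-1}=0$ along this subset. An $L$-jet at $x_0$ would give a morphism $\Spec(\C[h]/(h^L))\to\cQ$ over the $h$-line with image in this subset, which is impossible. The claim follows from our choice of $x_0$.

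\textit{Step 3: conclusion.} Let $(V',W')$ be as at the end of Step 1. Say that $i$ is \textit{regular} if $\mu_i=\mu_{i+L-1}$. All Jordan blocks of $h$ on $V/V_i$ then have size $\geq L$, so $V/(V_i+h^LV)$ is free of rank $\mu_i$ over $\C[h]/(h^L)$. Let $i^+$ be the least regular integer $\geq i$. As the sequence $(\mu_i)$ drops at most $D$ times, one has $i^+\leq i+DL$. Define regular integers for $(\nu_i)$, and $i^*\leq i+DL$, in the same way.

The distinct modules among the images of the $V_{i^+}$ and the $W_{i^*}$ modulo $h^L$ form an $L$-jet, in whose type we record all the inclusions that hold. By Step 2, there is a flag of this type on some $X_a$ with $a\neq0$. For $s\geq0$, let $\widetilde V_s$ and $\widetilde W_s$ be its terms corresponding to the indices $\lfloor s\rfloor^+$ and $(\lfloor s\rfloor+2DL)^*$ respectively. Then $b(\widetilde V_s,\widetilde V_t)\subset\widetilde W_{s+t}$. This defines a filtration of $E_{j+1,x'}$ for each $x'\in X_a$, trivial for all but finitely many $x'$. As $x'\notin Z_j$, these modules are $2\beta_j$-semistable. Summing over $x'$ gives
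$$\beta_j\sum_{i\geq0}\nu_{(i+2DL)^*}\leq\sum_{i\geq0}\mu_{i^+}.$$
The sum on the left is at least $\sum_{i\geq3DL}\nu_i\geq\ell(W/W')-3D^2L$, and the one on the right is at most $\ell(V/V')$. We can take $C_j:=3\beta_jD^2L$.
\end{proof}

\subsection{Construction of the model}\label{parmodel}

\begin{proof}[Proof of Theorem \ref{thmodel}]
Starting from a model prepared above dimension $m\geq0$, we construct one prepared above dimension $m-1$.

Let $\Sigma$ be as in \S\ref{parslices}. A pair in $E_{m,k}$ specializes, at a general $x\in\Sigma$, to a pair in $E_{m,x}$ with the same colengths. By Proposition \ref{propbounded}, one has $\delta_{\beta_m}\leq C_m$ on the pairs in all the $E_{m,k}$. As $\beta_m>\sigma_m$, those with $\delta_{\sigma_m}\geq0$ have bounded colengths. Hence $\delta_{\sigma_m}$ attains a maximum over all $k$ and all pairs, say at $(V',W')$ in $E_{m,k}$.

Using \eqref{genericpoint}, choose finitely many global sections of $\cV$ generating $V'$, and let $\cV_\Sigma$ be the subsheaf generated by them and by $\cI^k\cV$. Define $\cW_\Sigma$ in the same way and add $b(\cV_\Sigma,\cV_\Sigma)$ to it, which does not change it at $\kp$. We replace $\cV$ and $\cW$ with the locally finite intersections $\bigcap_\Sigma\cV_\Sigma$ and $\bigcap_\Sigma\cW_\Sigma$.

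The new sheaf $\cV$ is nonzero. This is clear if $m<n$. If $m=n$, it holds because pairs with $V'=0$ have $\delta_{\sigma_n}\leq\sigma_nr-N<0$. Nothing has changed outside of $Z_m$, so the new model is prepared above dimension $m$.

By maximality and additivity of lengths, one now has $\delta_{\sigma_m}\leq0$ on all pairs in all the $E_{m,k}$, for each $\Sigma$. By Lemmas \ref{lembasic} (i) and \ref{lemKempf}, the $E_{m,k}\otimes_\kappa\bar\kappa$ are $\sigma_m$-semistable. Semistability is a constructible condition, as it forbids the existence of flags of finitely many types. Apply Proposition \ref{propbounded} to the new model, choose $k$ as in Lemma \ref{lembasic} (iii), and use \eqref{generic}. This shows that $E_{m,x}$ is $\sigma_m$-semistable for $x\in\Sigma$ outside of a nowhere dense closed analytic subset.

Let $Z_{m-1}$ be the union of these subsets and of the components of $Z_m$ of dimension $<m$. If $x\notin Z_m$, then $E_{m,x}$ is $\sigma_m$-semistable by Lemma \ref{lemcut}. If $m\geq1$, choose $z_{m-1}$ by Lemma \ref{lemproj}. The model is now prepared above dimension $m-1$.

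We eventually reach a model prepared above dimension $-1$. For $x\in Z_m\setminus Z_{m-1}$, apply Lemma \ref{lembasic} (ii) to the pairs in $E_{m,x}$ that contain $\km_xE_{m,x}$. This shows that the fiber at $x$ has slope $\geq\sigma_m/2\geq2^{m-1}\sigma$.
\end{proof}

\section{Configurations of isotropic vectors}\label{secconf}

In this section, we fix $m\geq0$ and a symmetric bilinear map $b:V\times V\to W$ over $\C$ of slope $\geq\tau:=2^{m+7}$. Set $v:=\dim V$ and $w:=\dim W$. The empty set has dimension $-\infty$.

\subsection{Complete intersections}

The next lemma combines a tangent space argument used by Cohen and Moshkovitz \cite{CM} with a Gauss sum estimate as in \cite{HB}.

\begin{lem}\label{lemci}
A subvariety of $V^p$ defined by $e\leq\tau/2$ equations $b(y_i,y_j)=0$, indexed by distinct pairs $i\leq j$, has pure dimension $pv-ew$.
\end{lem}

\begin{proof}
Let $\Lambda$ be an irreducible component of the set of those $\lambda\in W^*$ such that $\lambda\circ b$ has rank $\leq\rho$. Let $K\subset V$ be the kernel of $\lambda\circ b$ for a general $\lambda\in\Lambda$. The rank being locally constant at $\lambda$, the tangent space $T_\lambda\Lambda$ annihilates $b(K,K)$. So $\dim\Lambda\leq\dim(V/K)/\tau\leq\rho/\tau$.

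For $(\lambda_{ij})\in(W^*)^e$, the rank of the form $\sum\lambda_{ij}b(y_i,y_j)$ on $V^p$ is at least the rank of each $\lambda_{ij}\circ b$. The locus where it is $\leq\rho$ therefore has dimension $\leq e\rho/\tau\leq\rho/2$.

Specialize the coefficients to a finite field of odd characteristic, preserving the dimensions of these loci and of our variety. Count the points of the latter over a finite extension $\F_Q$ by means of an additive character. A form of rank $\rho$ has a Gauss sum of modulus $Q^{pv-\rho/2}$, and there are $O(Q^{\rho/2})$ such forms. The number of points is thus $O(Q^{pv-ew})$. The Lang--Weil estimates bound the dimension from above, and Krull's theorem bounds it from below.
\end{proof}

\subsection{Good configurations}\label{pargood}

A tuple $(y_1,\dots,y_k)$ in $V$ is \textit{free} if the map $V\to W^k$ given by $u\mapsto(b(y_i,u))_i$ is onto. A $p$-\textit{configuration} is a tuple $\by=(y_1^-,y_1^+,\dots,y_p^-,y_p^+)$ with $q(y_i^\pm)=0$, and with $b(y_i^\pm,y_j^\pm)=0$ for $i\neq j$ and all choices of signs. There is no condition on $b(y_i^-,y_i^+)$. These $2p^2$ equations define a variety $Y_p\subset V^{2p}$.

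Set $P:=2m+1$ and $\gamma:=Pm+1$. One checks that
\begin{equation}\label{numeric}
2(2P^2+2P\gamma)=4(2m+1)(2m^2+3m+2)\leq2^{m+7}.
\end{equation}
By Lemma \ref{lemci}, the variety $Y_p$ has pure dimension $d_p:=2pv-2p^2w$ for $p\leq P$.

We define constructible subsets $B_p\subset Y_p$ by descending induction. Let $B_P$ be the set of configurations that are not free. For $p<P$, let $B_p$ be the set of configurations that are not free, or over which the fiber of the forgetful map $B_{p+1}\to Y_p$ has dimension $\geq d_{p+1}-d_p-m$. Configurations outside of $B_p$ are said to be \textit{good}. This condition is constructible jointly in $b$ and $\by$.

\begin{lem}\label{lemgood}
The empty configuration is good. If $p<P$, any good $p$-configuration extends to a good $(p+1)$-configuration.
\end{lem}

\begin{proof}
Consider the variety of tuples $(\by,u_1,\dots,u_\gamma)$ with $\by\in Y_p$ and $b(y_i^\pm,u_l)=0$ for all $i$ and $l$. By Lemma \ref{lemci} and \eqref{numeric}, it has dimension $d_p+\gamma(v-2pw)$. Its fiber over a configuration that is not free has dimension $\geq\gamma(v-2pw+1)$. Such configurations therefore have codimension $\geq\gamma$ in $Y_p$. Descending induction gives $\dim B_p\leq d_p-\gamma+(P-p)m$, so $B_0=\varnothing$.

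The fibers of $Y_{p+1}\to Y_p$ are nonempty, and a count of equations shows that they have dimension $\geq d_{p+1}-d_p$. Those over good configurations are thus not contained in $B_{p+1}$.
\end{proof}

\section{The Oka principle}\label{secOka}

We keep the notation of Theorem \ref{thOka}. Fix a proper injective holomorphic map $S\to\C^M$, and identify coherent sheaves on $S$ with their direct images. A \textit{box} is a product of $2M$ compact intervals, possibly reduced to points, in $\C^M=\R^{2M}$. A section on a box is a section on some neighborhood of it. We freely use Cartan's Theorems A and B on boxes.

\subsection{Regular zeros}

In this paragraph and the next, $\cV$ may be replaced with any coherent subsheaf defined near the box under consideration. Configurations of sections of $\cV$, and free tuples of sections, are defined as in \S\ref{pargood}. By Nakayama's lemma, freeness can be checked on fibers. A \textit{regular zero} is a section $y$ of $\cV$ such that $q(y)=0$ and $b(y,-):\cV\to\cW$ is onto. We let $\by^\perp\subset\cV$ be the orthogonal of a tuple $\by$. If $\by$ is free, the sheaf $\by^\perp$ surjects onto the orthogonal of $\by(x)$ in the fiber at $x$, by right exactness of the tensor product.

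\begin{lem}\label{lemIFT}
Let $y$ be a regular zero on a box $K$. Let $k_1,\dots,k_a$ be sections of $y^\perp$ and let $w$ be a section of $\cW$ on $K$. There is a holomorphic family $y_{t,\eta}$ of sections of $\cV$ on $K$, for $(t,\eta)\in\C^a\times\C$ small, with $y_{0,0}=y$ and $q(y_{t,\eta})=\eta w$, whose derivative with respect to $t_i$ at the origin is $k_i$.
\end{lem}

\begin{proof}
Choose generators $w_l$ of $\cW$ and sections $u_l$ with $2b(y,u_l)=w_l$. Write $w=\sum g_lw_l$. Then
$$q\Big(y+\sum t_ik_i+\sum c_lu_l\Big)=\sum\big(c_l+Q_l(t,c)\big)w_l$$
for some quadratic forms $Q_l$ with holomorphic coefficients. Solve $c_l+Q_l(t,c)=\eta g_l$ by the implicit function theorem.
\end{proof}

\subsection{Gluing along a wall}

Let $\xi$ be a real coordinate of $\C^M$, up to sign and translation. For a box $K$ meeting $\{\xi=0\}$, set $K^\pm:=K\cap\{\pm\xi\geq0\}$ and $K^0:=K^-\cap K^+$.

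\begin{prop}\label{propglue}
Let $y^\pm$ be regular zeros on $K^\pm$. Let $v$ be a section on $K^0$ such that $q(v)=b(v,y^\pm)=0$ and $(y^-,v,y^+)$ is free. Then there are regular zeros on $K$ that converge to $y^-$ uniformly on compact subsets of $K\cap\{\xi<0\}$.
\end{prop}

\begin{proof}
\textit{Step 1: a conic of solutions.} Apply Lemma \ref{lemIFT} to the regular zero $v$ of $(y^-,y^+)^\perp$, with $w=-2b(y^-,y^+)$. After deforming $v$ and multiplying $y^+$ by a small $\eta\neq0$, the triple is still free, and the Laurent polynomial
$$Y:=\zeta^{-1}y^-+v+\zeta y^+$$
satisfies $q(Y)=0$ on $K^0$.

Choose complex coordinates with $\xi=\mathrm{Re}\,z$, where $z$ is the first coordinate. Let $\Omega$ be the interior of a box slightly larger than $K$, and let $\varepsilon>0$ be small. Set $\Omega^-:=\Omega\cap\{\xi<2\varepsilon\}$, $\Omega^+:=\Omega\cap\{\xi>-2\varepsilon\}$ and $\Omega^0:=\Omega^-\cap\Omega^+$. We choose $\Omega$ and $\varepsilon$ so that the finitely many data below are holomorphic and bounded on the relevant sets.

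Fix a surjection $\cO^a\to\cV$ and a presentation $\cO^s\xrightarrow{\rho}\cO^k\to\cW\to0$, where $\cO:=\cO_{\C^M}$. Lift $b$ to a symmetric bilinear map $B:\cO^a\times\cO^a\to\cO^k$, and lift $y^\pm$ and $v$ to $\cO^a$. Then
\begin{equation}\label{idzero}
B(Y,Y)=\rho G,\qquad G=\sum_{|i|\leq2}G_i\zeta^i,
\end{equation}
with $G_{\pm2}$ defined on $\Omega^\pm$ and the other $G_i$ on $\Omega^0$. The equality of the coefficients of $\zeta^{\pm2}$ holds on $\Omega^\pm$. By freeness and regularity, there are matrices such that
\begin{align}
2B(Y,u_j)-\rho g_j&=\zeta^j\,\mathrm{Id}_k&&\textrm{on }\Omega^0,\textrm{ for }j\in\{-1,0,1\},\label{idmiddle}\\
2B(y^\pm,u^\pm)-\rho g^\pm&=\mathrm{Id}_k&&\textrm{on }\Omega^\pm.\label{idends}
\end{align}
Here $u_j$, $u^\pm$ and $g^\pm$ do not depend on $\zeta$, and $g_j$ only involves $\zeta^{-1}$, $1$ and $\zeta$.

\textit{Step 2: weighted spaces.} From now on, $\zeta:=e^{Tz}$ with $T\to+\infty$. For an interval $I=[\alpha,\alpha']$ and a function $f$ on $\Omega$, set
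$$\|f\|_I:=\sup_\Omega\,|f|/\max(|\zeta|^\alpha,|\zeta|^{\alpha'}).$$
Let $H_I$ be the space of bounded holomorphic functions on $\Omega$, or of vectors of such, with this norm. One has $\|ff'\|_{I+I'}\leq\|f\|_I\|f'\|_{I'}$, and $\|f\|_I$ decreases as $I$ grows. A function or an operator depending on $T$ is \textit{moderate} if its norm grows at most polynomially in $T$, and \textit{negligible} if its norm decays exponentially.

Let $\mathcal K$ be the Cauchy--Green operator in the variable $z$. It is bounded for the sup norm, it solves $\partial/\partial\bar z$, and it preserves holomorphy in the other variables. We use it in two ways.

(a) \textit{If $-2\leq\alpha\leq\nu\leq\alpha'\leq2$, there is a moderate linear decomposition $f=f'+f''$ of $f\in H_{[\alpha,\alpha']}$, with $f'\in H_{[\alpha,\nu]}$ and $f''\in H_{[\nu,\alpha']}$.} Indeed, let $\psi$ be a fixed cutoff function evaluated at $T\xi$, equal to $1$ for $\xi\leq0$ and to $0$ for $\xi\geq1/T$. Take
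$$f':=\psi f-\zeta^\nu\mathcal K(\zeta^{-\nu}f\,\partial\psi/\partial\bar z).$$
The second term is $O(T)\|f\|_{[\alpha,\alpha']}|\zeta|^\nu$, which proves (a).

(b) Set $I^-:=[0,\frac14]$, $I^+:=[-\frac14,0]$ and $I^0:=[-\frac14,\frac14]$. Fix $\bullet\in\{-,0,+\}$. Let $\chi^\bullet$ be a cutoff function of $\xi$ that is supported in $\Omega^\bullet$, and equal to $1$ on the analogous set defined with $\varepsilon$ instead of $2\varepsilon$. \textit{If $c$ is holomorphic and bounded on $\Omega^\bullet$, there is $c^\sharp$ holomorphic on $\Omega$ such that $c^\sharp-\chi^\bullet c$ is negligible for $\|\cdot\|_{I^\bullet}$.} For $\bullet=-$, take
$$c^\sharp:=\chi^-c-\zeta^{1/4}\mathcal K(\zeta^{-1/4}c\,\partial\chi^-/\partial\bar z),$$
whose second term is $O(e^{-\varepsilon T/4})|\zeta|^{1/4}$. The case $\bullet=+$ is symmetric. For $\bullet=0$, use one correction on each side.

A bounded function vanishing where $\chi^\bullet=1$ is negligible for $\|\cdot\|_{I^\bullet}$. Consequently, if a polynomial identity of degree $\leq2$, with bounded coefficients on $\Omega$, holds between functions on $\Omega^\pm$, then it holds between the $c^\sharp$ up to an error that is negligible in $H_{2I^\pm}$. An identity that holds on $\Omega^0$, between functions of any of the three kinds, holds between the $c^\sharp$ up to an error that is negligible in $H_{[-1/2,1/2]}$.

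\textit{Step 3: the linearized equation.} Apply (b) to all coefficients. Then $Y^\sharp$ is moderate in $H_{[-1,1]}$ and, by \eqref{idzero}, the error $e:=B(Y^\sharp,Y^\sharp)-\rho G^\sharp$ is negligible in $H_{[-2,2]}$. We claim that
$$\Delta:H_{[-1,1]}\oplus H_{[-2,2]}\to H_{[-2,2]},\qquad\Delta(u,g):=2B(Y^\sharp,u)-\rho g$$
has a moderate right inverse $R$. By a Neumann series, it suffices to construct one up to a negligible operator.

If $f\in H_{[j-1/2,j+1/2]}$ with $j\in\{-1,0,1\}$, use $(u,g):=(u_j^\sharp,g_j^\sharp)\,\zeta^{-j}f$. It is moderate in $H_{[-3/4,3/4]}\oplus H_{[-7/4,7/4]}$, and $\Delta(u,g)-f$ is negligible in $H_{[-2,2]}$ by \eqref{idmiddle}. In view of (a), this deals with $f\in H_{[-3/2,3/2]}$.

If $f\in H_{[-2,-3/2]}$, use $(u,g):=(\zeta(u^-)^\sharp f,(g^-)^\sharp f)$, which is moderate in the source of $\Delta$. By \eqref{idends}, up to an error that is negligible in $H_{[-2,-1]}$,
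$$\Delta(u,g)=f+2B\big(\zeta v^\sharp+\zeta^2(y^+)^\sharp,(u^-)^\sharp f\big).$$
The last term is moderate in $H_{[-5/4,3/4]}$, so it can be removed by the previous case. The case of $H_{[3/2,2]}$ is symmetric. The claim follows from (a).

\textit{Step 4: the exact solution.} Write $Rf=(u(f),g(f))$. As $e$ is negligible and $R$ is moderate, the contraction principle gives a negligible solution of $f=-e-B(u(f),u(f))$ for large $T$. Then $\widetilde Y:=Y^\sharp+u(f)$ satisfies $B(\widetilde Y,\widetilde Y)=\rho(G^\sharp+g(f))$, so its image in $\cV$ is a zero of $q$.

The operator $(u,g)\mapsto2B(\widetilde Y,u)-\rho g$ is a negligible perturbation of $\Delta$, hence is onto. As its image contains the constant vectors, this zero is regular. So is its product with the unit $\zeta$. Finally, our estimates show that $\zeta\widetilde Y$ tends to $y^-$ uniformly on $\Omega\cap\{\xi\leq-\varepsilon'\}$, for all $\varepsilon'>0$.
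\end{proof}

\subsection{Induction on boxes}\label{parboxes}

If $p>2m$, the image of $Z_m$ by any $p$ real coordinates of $\C^M$ has measure zero. Choosing their elements at random, we can therefore fix countable dense subsets $\Gamma_1,\dots,\Gamma_{2M}$ of $\R$ with the following property. Any affine subspace obtained by assigning to $p>2m$ distinct real coordinates values in the corresponding $\Gamma_i$ is disjoint from $Z_m$. We say that a box \textit{has level} $p$ if it lies in a subspace defined by $p$ such assignments.

A configuration of sections on a box $K$ is \textit{good} if its value at each point $x\in K\cap(Z_m\setminus Z_{m-1})$ is good in the sense of \S\ref{pargood}, for this integer $m$.

\begin{lem}\label{lemperturb}
Let $\by$ be a good $p$-configuration on a box $K$. Assume that the wall $K^0$ has level $p+1$, and let $y^\pm$ be regular zeros of $\by^\perp$ on $K^\pm$. After arbitrarily small deformations of these regular zeros, the configuration $(\by,y^-,y^+)$ is good on $K^0$.
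\end{lem}

\begin{proof}
Apply Lemma \ref{lemIFT} in $\by^\perp$, with $w=0$ and with the $k_i$ generating $(\by,y^\pm)^\perp$. Using independent parameters for the two signs, we get families of regular zeros $y^\pm_t$ with $t\in\C^a$ small. By Nakayama's lemma, the derivatives of $y_t^\pm$ still generate $(\by,y_t^\pm)^\perp$ for $t$ small.

Let $x\in Z_m\setminus Z_{m-1}$ be a point near $K^0$ at which $\by$ is good, so $p+1\leq2m$. The map $t\mapsto(y_t^-(x),y_t^+(x))$ is a submersion to the free locus of the fiber of $Y_{p+1}\to Y_p$ over $\by(x)$, which is smooth of dimension $d_{p+1}-d_p$. By the definition of $B_p$, the parameters $t$ for which $(\by,y^-_t,y_t^+)$ is not good at $x$ have codimension $>m$.

Decompose $Z_m\setminus Z_{m-1}$ into countably many submanifolds on which the fibers of $\cV$ and $\cW$ have constant dimension. Over each of them, the bad couples $(x,t)$ just described form a locally constructible set of dimension $<a$. The union of their projections to $\C^a$ has measure zero. Choose $t$ outside of it.
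\end{proof}

\begin{prop}\label{propboxes}
Let $\by$ be a good $p$-configuration on a box $K$ of level $p$. Then $\by^\perp$ has a regular zero on $K$.
\end{prop}

\begin{proof}
We argue by induction on the dimension of $K$, for all $p$ at once.

Let $K=\{x\}$. We may assume that $x\in Z_m\setminus Z_{m-1}$ for some $m$, so $p\leq2m<P$. By Lemma \ref{lemgood}, there is a germ $y$ in $\by^\perp$ such that $(\by,y)$ is free and $q(y)\in\km_x\cW_x$. Choose $w_l$ and $u_l$ as in the proof of Lemma \ref{lemIFT}, with the $u_l$ in $\by^\perp$. Write $q(y)=\sum g_lw_l$ with $g_l(x)=0$. Solving $g_l+c_l+Q_l(c)=0$ near $x$ gives a regular zero $y+\sum c_lu_l$.

Assume now that the $i$-th real coordinate is not constant on $K$. By induction, $\by^\perp$ has a regular zero near each slice of $K$ by this coordinate. By compactness, one can cut $K$ into finitely many slabs carrying regular zeros, along walls with coordinates in $\Gamma_i$. These walls have level $p+1$. We glue across them one at a time, as follows.

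Given regular zeros $y^\pm$ on the two sides of a wall $K^0$, use Lemma \ref{lemperturb} to make $(\by,y^-,y^+)$ good on $K^0$. By induction, its orthogonal has a regular zero $v$ on $K^0$. The triple $(y^-,v,y^+)$ is then free in $\by^\perp$, and Proposition \ref{propglue} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thOka}]
We may assume that $\cW\neq0$. By Lemma \ref{lemgood} and Proposition \ref{propboxes} with $p=0$, there are regular zeros on all boxes.

Let $y^-$ be a regular zero on a box $K$, and let $K'\supset K$ be obtained by moving one face. Choose a wall of level $1$ slightly beyond this face of $K$, such that $y^-$ is defined up to it. Choose any regular zero $y^+$ on the rest of $K'$. The gluing procedure in the proof of Proposition \ref{propboxes} approximates $y^-$ uniformly on $K$ by regular zeros on $K'$. Iterating, the same holds for all boxes $K'\supset K$.

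Start from a regular zero on a box whose interior meets $S$. It does not vanish identically there, because $\cW\neq0$. Approximating it successively on an exhaustion of $\C^M$ by boxes, with errors of small enough sum, yields in the limit a nonzero $y\in\cO(S)^N$ with $q(y)=0$.
\end{proof}

\subsection{Proof of the main results}\label{parproof}

Theorem \ref{thmain} follows from Theorem \ref{thmodel} applied with $\sigma=2^8$, and from Theorem \ref{thOka}.

\begin{proof}[Proof of Corollary \ref{coru}]
Choose $f_1,\dots,f_n\in\cO(S)$ that are local coordinates at a smooth point. The Pfister form $\langle\!\langle f_1,\dots,f_n\rangle\!\rangle$ is anisotropic over $\C(\!(f_1)\!)\cdots(\!(f_n)\!)$, hence over $\cM(S)$. This proves the lower bound.

Assume that, over a field, all systems of $r$ quadratic forms in more than $cr$ variables have a nontrivial zero. The same then holds over its algebraic extensions, by restriction of scalars. It holds with $2c$ instead of $c$ over its field of rational functions in one variable: looking for polynomial solutions of large degree $e$ gives $2re+O(1)$ equations in $N(e+1)$ unknowns. The upper bounds now follow from Theorem \ref{thmain}.
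\end{proof}

\begin{proof}[Proof of Corollary \ref{corcd}]
Let $F/\cM(S)$ be algebraic and let $I(F)$ be the fundamental ideal of its Witt ring. By \cite{Voevodsky,OVV}, one has $H^k(F,\Z/2)\simeq I(F)^k/I(F)^{k+1}$, functorially in $F$. By Corollary \ref{coru}, all $(n+9)$-fold Pfister forms over $F$ are isotropic, hence hyperbolic, so $H^{n+9}(F,\Z/2)=0$. This proves the first assertion.

A class in $H^k(\cM(S),\Z/2)$ is represented by an anisotropic form of even rank $\leq2^{n+8}$. This form is a sum of at most $2^{n+7}$ binary forms, each of which becomes hyperbolic after adjoining one square root.
\end{proof}

\section{Complements on comparison theorems}\label{seccompa}

Both results of this section exploit singularities of unbounded complexity.

\subsection{Generic comparison and splitting degrees}

\begin{prop}\label{propindex}
Fix $k,m,n\geq1$. Assume that \eqref{compagen} is onto for all normal Stein spaces of dimension $n+1$. Then there is $d$ such that, for all integral complex varieties $X$ of dimension $n$, any class in $H^k(\C(X),\Z/m)$ is killed by an extension of degree $\leq d$.
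\end{prop}

\begin{proof}
Otherwise, there are smooth projective varieties $X_j$ of dimension $n$, complements $U_j\subset X_j$ of hypersurface sections, and classes $\alpha_j\in H^k(U_j,\Z/m)$ whose splitting degrees over $\C(X_j)$ tend to infinity. Let $S_j$ be a normal affine cone over $X_j$ and let $S$ be the disjoint union of the $S_j$. The pullbacks of the $\alpha_j$ define an element of the right-hand side of \eqref{compagen}.

A preimage of it comes from the \'etale cohomology of an affine complex variety, where it is killed by a finite surjective morphism \cite[Theorem 1.1]{Bhatt}. We deduce finite normal covers $S_j'\to S_j$, of degree bounded by some $d$, such that $\alpha_j$ vanishes on the complement of a hypersurface of $S'_j$.

Blow up the vertex of $S_j$ and normalize in $S_j'$. Let $X'$ be an irreducible component of the inverse image of the exceptional divisor $X_j$. It is a projective variety, finite of degree $\leq d$ over $X_j$. On a small enough dense Zariski-open subset, it is a smooth divisor with trivial normal bundle that meets no other component of the above hypersurface. Pushing this subset off $X'$ shows that $\alpha_j$ vanishes on it. By Artin's comparison theorem, $\C(X')$ kills $\alpha_j$, a contradiction.
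\end{proof}

The conclusion of Proposition \ref{propindex} holds for $k=2$ by a theorem of Matzri \cite{Matzri}, and for $m=2$ by the proof of Corollary \ref{corcd}. In general, it is an instance of the higher period-index problem studied by Krashen \cite{Krashen}.

\subsection{Torsion in \texorpdfstring{$\cH^2_S(\Z)$}{H2(Z)}}\label{partorsion}

\begin{proof}[Proof of Theorem \ref{thtorsion}]
For $j\geq2$ even, consider the normal surface
$$T_j:=\Big\{w^2=\prod_{l=1}^{2j}(y-lx)\Big\}\subset\C^3,$$
which is homogeneous for the weights $(1,1,j)$. Set $S_j:=T_j/\{\pm1\}$ and let $S$ be the disjoint union of the $S_j$. Away from the vertex, the function $g:=\prod_{l\leq j}(y-lx)$ on $S_j$ is locally a unit times a square. Its square root defines a class $\chi_j\in H^1(S_j\setminus\{0\},\Z/2)$. The Bocksteins of the $\chi_j$ form a $2$-torsion class $\alpha\in H^2(S\setminus\{x^2=0\},\Z)$.

Let $v_j$ be the weighted order at the vertex of $T_j$. Fix a nonprincipal ultrafilter on the set of indices $j$, and let $\kp\subset\cO(S)$ be the prime ideal of those $a$ such that $v_j(a)$ tends to infinity along it. As $x^2\notin\kp$, the class $\alpha$ has a germ at $\kp$. We show that this germ is nonzero.

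Fix $a\notin\kp$ divisible by $x^2$. Choose $j$ with $v_j(a)<j$. The leading term $a_0$ of $a$ on $T_j$ is then a form of degree $<j$ in $x$ and $y$. So there are $l\leq j<l'\leq2j$ such that $a_0$ vanishes at neither $(1,l,0)$ nor $(1,l',0)$. Join these points by a path in $T_j\setminus\{a_0=0\}$. For $\varepsilon>0$ small, the orbit of this path under the circle of radius $\varepsilon$ in $\C^\times$ avoids $\{a=0\}$.

Let $\gamma_l$ be the loop in $S_j$ given by $t\mapsto\varepsilon e^{i\pi t}(1,l,0)$ for $t\in[0,1]$, and define $\gamma_{l'}$ similarly. The above orbit shows that $2(\gamma_l-\gamma_{l'})=0$ in $H_1(S_j\setminus\{a=0\},\Z)$. Up to invertible functions of $y/x$, a square root of $g$ is $wx^{-j/2}$ along $\gamma_l$, and $x^{j/2}$ along $\gamma_{l'}$. These transform with opposite signs under $-1$, so $\chi_j(\gamma_l-\gamma_{l'})\neq0$.

As $\chi_j$ does not vanish on the torsion of $H_1(S_j\setminus\{a=0\},\Z)$, it has no integral lift there. Hence $\alpha$ is nonzero on $S\setminus\{a=0\}$, as required.
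\end{proof}

\begin{thebibliography}{OVV07}

\bibitem[Ben23]{Compacta}
O. Benoist, \emph{\'Etale cohomology of algebraic varieties over Stein compacta}, arXiv:2305.06054.

\bibitem[Ben24]{Surface}
O. Benoist, \emph{On the field of meromorphic functions on a Stein surface}, arXiv:2410.16809.

\bibitem[Ben26]{Benoist}
O. Benoist, \emph{\'Etale cohomology of Stein algebras}, arXiv:2604.05625.

\bibitem[Ber26]{Beraldo}
D. Beraldo, \emph{Forms over nonreal function fields}, arXiv:2612.04301.

\bibitem[Bha12]{Bhatt}
B. Bhatt, \emph{Annihilating the cohomology of group schemes}, Algebra Number Theory \textbf{6} (2012).

\bibitem[CM22]{CM}
A. Cohen and G. Moshkovitz, \emph{Structure vs.\ randomness for bilinear maps}, Discrete Anal. (2022).

\bibitem[DGX26]{DGX}
Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[GR79]{GR}
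H. Grauert and R. Remmert, \emph{Theory of Stein spaces}, Springer, 1979.

\bibitem[HB10]{HB}
D. R. Heath-Brown, \emph{Zeros of systems of $\mathfrak p$-adic quadratic forms}, Compos. Math. \textbf{146} (2010).

\bibitem[Hu13]{Hu}
Y. Hu, \emph{The Pythagoras number and the $u$-invariant of Laurent series fields in several variables}, arXiv:1303.1005.

\bibitem[Kem78]{Kempf}
G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[Kra16]{Krashen}
D. Krashen, \emph{Period and index, symbol lengths, and generic splittings in Galois cohomology}, Bull. Lond. Math. Soc. \textbf{48} (2016).

\bibitem[Lan52]{Lang}
S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952).

\bibitem[Lee13]{Leep}
D. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. reine angew. Math. \textbf{679} (2013).

\bibitem[Mat16]{Matzri}
E. Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. \textbf{368} (2016).

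\bibitem[Nar60]{Nar}
R. Narasimhan, \emph{Imbedding of holomorphically complete complex spaces}, Amer. J. Math. \textbf{82} (1960).

\bibitem[OVV07]{OVV}
D. Orlov, A. Vishik and V. Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. \textbf{165} (2007).

\bibitem[Pou69]{Pourcin}
G. Pourcin, \emph{Th\'eor\`eme de Douady au-dessus de $S$}, Ann. Scuola Norm. Sup. Pisa \textbf{23} (1969).

\bibitem[Voe03]{Voevodsky}
V. Voevodsky, \emph{Motivic cohomology with $\Z/2$-coefficients}, Publ. Math. IH\'ES \textbf{98} (2003).

\end{thebibliography}

\end{document}
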